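\documentclass[reqno]{amsart}
\usepackage[a4paper,centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\OO{\mathcal O}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\sL{\mathscr L}
\def\sP{\mathscr P}
\def\sD{\mathscr D}
\def\sU{\mathscr U}
\def\eps{\varepsilon}
\def\bu{\mathbf u}
\def\gap{\operatorname{gap}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\d}{\mathrm d}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[A thermally stirred Cahn--Hilliard equation]
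{Construction and anomalous dynamic scaling of\\ a thermally stirred stochastic convective\\ Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H17, 35R60, 60J46, 82C27, 82C31}
\keywords{Stochastic Cahn--Hilliard equation; convection; Model H; dynamic critical exponent; effective viscosity; spectral gap.}

\begin{abstract}
A three-dimensional Cahn--Hilliard equation with conservative space--time white noise is considered, in which the random convecting velocity is the fluctuating Stokes flow of the mixture itself. With the Ornstein--Zernike free energy, this nonlinear singular system is the form of Model~H underlying Kawasaki's theory of critical binary fluids. Its Galerkin approximations are shown to converge, without counterterms, to a reversible Markov process. It is then proved that the effective mobility and the effective viscosity both diverge at the critical point: they lie between $c\,\xi^{\theta}$ and $C\xi^{1-\theta}$, where $\xi$ is the correlation length and $\theta>0$, uniformly in the volume. At criticality, the relaxation time on a torus of size $L$ lies between $cL^{3+\theta}$ and $CL^{4-\theta}$. Hence the dynamic exponent differs both from the value $4$ of the equation without flow and from the value $3$ of first-order mode coupling. The proof rests on two mutually dual hole-filling inequalities in Fock space.
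\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the stochastic convective Cahn--Hilliard system
\begin{align}
\label{eq1}
\partial_t\varphi-\Delta\mu+\bu\cdot\nabla\varphi=\sqrt2\,\div\dot W\qquad&\text{in }(0,\infty)\times\OO\,,\\
\label{eq2}
\mu=-\Delta\varphi+m^2\varphi\qquad&\text{in }(0,\infty)\times\OO\,,\\
\label{eq3}
-\Delta\bu+\nabla\pi=\mu\nabla\varphi+\sqrt2\,\div\dot W'\,,\quad\div\bu=0\qquad&\text{in }(0,\infty)\times\OO\,,\\
\label{eq4}
\varphi(0)=\varphi_0\qquad&\text{in }\OO\,,
\end{align}
on the torus $\OO=(\R/2\pi L\Z)^3$. Here $\varphi$ is the deviation of the concentration of a binary fluid from its mean, $\mu$ is the chemical potential, $\bu$ is the velocity, which has zero mean, and $\pi$ is the pressure. The independent space--time white noises $\dot W$ and $\dot W'$ are the thermal flux and the thermal stress. Units are chosen so that the bare mobility, the bare viscosity, the temperature and the capillarity coefficient equal one. The correlation length is $\xi=1/m$, and $m=0$ is the critical point.

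The equation without flow goes back to Cahn \& Hilliard \cite{CH} and, with thermal noise, to Cook \cite{Cook}. Coupled with a fluctuating flow, it is Model~H in the classification of Hohenberg \& Halperin \cite{HH}. The system \eqref{eq1}--\eqref{eq4} is its creeping-flow version for the Ornstein--Zernike free energy
\[
\mathcal H(\varphi)=\frac12\int_\OO\left(|\nabla\varphi|^2+m^2\varphi^2\right),
\]
which is the second-order expansion of the Cahn--Hilliard energy about a homogeneous state. This is the setting of mode-coupling theory \cite{Kaw,Fer,Onuki}. Although \eqref{eq2} is linear, the system is not: eliminating $\bu$ produces a nonlocal cubic drift and a transport noise. Moreover, $\varphi$ is a distribution of regularity just below $-1/2$, so that the products in \eqref{eq1} and \eqref{eq3} have no classical meaning.

Our starting point is the work of Scarpa \cite{Sca}, who studies \eqref{eq1} with a double-well potential, a spatially regular noise, and a prescribed random velocity acting as a control. He observes that in applications the velocity should solve a stochastic equation of its own, driven by an independent Wiener process. He also motivates velocity control by the strong influence of convection on the mixture, shown in \cite{FFIT} for prescribed mixing flows. We take for $\bu$ the equation dictated by statistical mechanics, and we ask how strong this influence is when the mixture reacts on the flow.

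Physics has a long-standing answer. Without flow, the critical relaxation time at length $L$ is $L^z$ with $z=4$. Convection by the thermal flow enhances the mobility, and a first-order computation gives $z=3$ \cite{KS,Kaw,Fer}. The concentration fluctuations, in turn, resist the flow and enhance the viscosity. Mode coupling and the renormalisation group \cite{SHH} predict that mobility and viscosity diverge like $\xi^{x_\lambda}$ and $\xi^{x_\eta}$, with $z=3+x_\eta$ and, up to a small static correction, $x_\lambda+x_\eta=1$. Experiments give $x_\eta\approx0.07$ \cite{BMZ}. To our knowledge, neither divergence has been proved for any version of Model~H.

The mathematical theory of the stochastic Cahn--Hilliard equation with function-valued solutions includes \cite{DPD}, and \cite{Bau} for transport-type noise. Couplings with fluid equations, under spatially regular noise, are treated for instance in \cite{TM,BNT}. Singular versions without flow are studied in \cite{RYZ,Yam,Gha}. These works do not cover the thermal noises in \eqref{eq1} and \eqref{eq3} together, and they do not address critical dynamics.

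The closest rigorous results on divergent transport coefficients concern other models. The resolvent method of Landim, Quastel, Salmhofer \& Yau \cite{LQSY} truncates a chaos expansion. It gives power-law bounds in one dimension \cite{LQSY,TTV} and logarithmic-type bounds in two \cite{LRY,CET}. For a passive particle in a given random flow, Armstrong, Bou-Rabee \& Kuusi \cite{ABK} iterate coarse-grained primal and dual quantities across scales.

We first construct the dynamics, as the limit of the Galerkin approximations of \eqref{eq1}--\eqref{eq4}. The tools are convergence of Dirichlet forms \cite{Mos} and estimates in Fock space, in the spirit of Gubinelli \& Perkowski \cite{GP}. We then prove the main result: both transport coefficients diverge at least like $\xi^\theta$ and at most like $\xi^{1-\theta}$, and
\[
3+\theta\le z\le4-\theta
\]
in the sense of two-sided bounds on the spectral gap.

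The difficulty is that the hydrodynamic coupling is not a perturbation at large scales, and that the two enhancements work against each other. We do not truncate the chaos expansion. Instead, we order Fock space by the total frequency of the quanta. A large-scale gradient produces a force on the fluid at smaller scales. This force either drives a flow or is screened by smaller-scale concentration fluctuations, and both cost energy. The outcome is a Caccioppoli-type inequality in Fock space, to which we apply Widman's hole-filling device \cite{Wid}. A dual inequality shows that a large-scale flow must excite smaller-scale fluctuations. These two inequalities are the new ingredient of the paper.

The scope of the result should be kept in mind. We do not treat a quartic term in the free energy. The exponent $\theta$ is not optimised, and we prove neither that $x_\lambda$ and $x_\eta$ exist as limits nor that they add up to one.

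Section~\ref{sec:main} fixes the setting and states the results. Section~\ref{sec:WP} constructs the dynamics. Section~\ref{sec:multi} proves the two multiscale estimates, and Section~\ref{sec:coef} deduces the bounds on the transport coefficients and on the spectral gap.

\section{Setting and assumptions}
\label{sec:main}
We write $(f,g):=\int_\OO fg$ and $\Gamma:=L^{-1}\Z^3\setminus\{0\}$. For $p\in\Gamma$ we set
\[
\omega_p:=(m^2+|p|^2)^{1/2}\,,\qquad\eps_p:=|p|\,\omega_p\,,\qquad\omega_*:=\min_{p\in\Gamma}\omega_p=(m^2+L^{-2})^{1/2}\,.
\]
The symbol $\int_p$ stands for the normalised sum $|\OO|^{-1}\sum_{p\in\Gamma}$. Constants implied by $\lesssim$ are absolute; in particular, they do not depend on $L$ or $m$. For every $\rho>0$,
\begin{equation}\label{sums}
\int_{|p|\le\rho}|p|^{-s}\lesssim\rho^{3-s}\quad(s=0,1,2)\,,\qquad
\int_{|p|\ge\rho}|p|^{-s}\lesssim\rho^{3-s}\quad(s=4,5)\,.
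\end{equation}
Also, a ball of radius $2K$, with $K\ge1/L$, contains $\gtrsim K^3|\OO|$ points of $L^{-1}\Z^3$.

The Gibbs measure $\gamma$ of $\mathcal H$ is the law of
\[
\varphi=|\OO|^{-1/2}\sum_{p\in\Gamma}\omega_p^{-1}\zeta_p\,e^{ip\cdot x}\,,
\]
where the $\zeta_p$ are standard complex Gaussian variables, independent except for the relations $\zeta_{-p}=\bar\zeta_p$. We denote by $\norm\cdot$ and $\ip\cdot\cdot$ the norm and the product of the complex space $L^2(\gamma)$. We let $\sP$ be the space of polynomials in finitely many $\zeta_p$, and $DF$ the $L^2(\OO)$-gradient of $F\in\sP$.

We work under the following assumptions.
\begin{description}
\item[A1] $L\ge1$ and $m\in[0,1]$.
\item[A2] $W$ and $W'$ are independent cylindrical Wiener processes on $L^2(\OO;\R^3)$ and $L^2(\OO;\R^{3\times3})$, respectively.
\item[A3] $\varphi_0$ is independent of $(W,W')$ and has a density $\varrho\in L^2(\gamma)$ with respect to $\gamma$.
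\end{description}

Let $(\sigma_\alpha)_\alpha$ be a basis of the real, solenoidal, zero-mean vector fields. We take it orthonormal for the product $\int_\OO\nabla\sigma:\nabla\sigma'$ and made of Fourier modes, each with a single pair of wave vectors $\pm k$. Then \eqref{eq3} reads $\bu\,\d t=\sum_\alpha\sigma_\alpha\,\d Y_\alpha$, where
\begin{equation}\label{Y}
\d Y_\alpha=(\mu\nabla\varphi,\sigma_\alpha)\,\d t+\sqrt2\,\d B_\alpha\,,\qquad Y_\alpha(0)=0\,,
\end{equation}
and the $B_\alpha:=-(W',\nabla\sigma_\alpha)$ are independent Brownian motions. Let $\Pi_N$ be the projection onto the space $H_N$ of real functions with frequencies in $\{p\in\Gamma:|p|\le N\}$, and let $\gamma_N$ be the image of $\gamma$ under $\Pi_N$. The Galerkin system is the Stratonovich equation
\begin{equation}\label{gal}
\d\varphi^N=\Delta\mu^N\,\d t-\sum_\alpha\Pi_N(\sigma_\alpha\cdot\nabla\varphi^N)\circ\d Y^N_\alpha+\sqrt2\,\Pi_N\div\d W\,,\qquad\varphi^N(0)=\Pi_N\varphi_0\,,
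\end{equation}
where $\mu^N$ and $Y^N_\alpha$ are given by \eqref{eq2} and \eqref{Y} with $\varphi=\varphi^N$. The sum has finitely many nonzero terms. Finally, for $F\in\sP$ we define
\[
V_\alpha F:=(DF,\sigma_\alpha\cdot\nabla\varphi)\,,\qquad
\cE_0(F):=\int\norm{\nabla DF}_{L^2(\OO)}^2\,\d\gamma\,,\qquad
\cE(F):=\cE_0(F)+\sum_\alpha\norm{V_\alpha F}^2\,.
\]

The first result gives a meaning to \eqref{eq1}--\eqref{eq4}.

\begin{thm}\label{thm1}
Assume {\bf A1--A3}. The form $\cE$ is finite on $\sP$ and closable. Let $\sD$ be the domain of its closure and $\sL$ the associated nonpositive self-adjoint operator. Equation \eqref{gal} has a unique global solution. For every $T>0$, as $N\to\infty$, the processes $\varphi^N$ converge in law in $C^0([0,T];H^{-3}(\OO))$ to a Markov process $\varphi$ with semigroup $e^{t\sL}$, for which $\gamma$ is reversible. Moreover, if $\varrho=1$, then for every $\alpha$
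\begin{equation}\label{GK}
\lim_{N\to\infty}\lim_{t\to\infty}\frac{\E|Y^N_\alpha(t)|^2}{2t}
=\min_{F\in\sD}\Big\{\cE_0(F)+\sum_\beta\norm{V_\beta F-\delta_{\alpha\beta}}^2\Big\}\,.
\end{equation}
\end{thm}

We take $\varphi$ as the solution of \eqref{eq1}--\eqref{eq4}, and read the transport coefficients off its equilibrium fluctuations. Without flow and with mobility $\lambda$, the mode $\zeta_q$ would have correlation time $1/(\lambda\eps_q^2)$. In a simple fluid of viscosity $\eta$, the left-hand side of \eqref{GK} would be $1/\eta$. This explains the next definition.

\begin{defin}
Let $\varrho=1$. The correlation time and the effective mobility at $q\in\Gamma$ are
\[
\tau(q):=\int_0^\infty\E\big[\,\overline{\zeta_q(\varphi(0))}\,\zeta_q(\varphi(t))\big]\,\d t=\ip{\zeta_q}{(-\sL)^{-1}\zeta_q}\,,\qquad
\lambda(q):=\frac1{\eps_q^2\,\tau(q)}\,.
\]
The effective viscosity $\eta_\alpha$ of the mode $\sigma_\alpha$ is the reciprocal of \eqref{GK}. The spectral gap is
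\[
\gap(L,m):=\inf\{\cE(F):\ F\in\sD\,,\ \norm F=1\,,\ \ip1F=0\}\,.
\]
\end{defin}

We can now state the main results.

\begin{thm}\label{thm2}
There are absolute constants $\theta\in(0,1/2)$ and $C\ge1$ with the following property. Under {\bf A1}, for every $q\in\Gamma$ with $|q|\le1$ and every mode $\sigma_\alpha$ with wave vectors $\pm q$,
\begin{align}
\label{mob}
C^{-1}\omega_q^{-\theta}&\le\lambda(q)\le C\,\omega_q^{-1+\theta}\,,\\
\label{visc}
C^{-1}\omega_q^{-\theta}&\le\eta_\alpha\le C\,\omega_q^{-1+\theta}\,.
\end{align}
\end{thm}

\begin{thm}\label{thm3}
Under {\bf A1}, and with the same $\theta$, we have
\[
L^{-2}\omega_*^{2-\theta}\lesssim\gap(L,m)\lesssim L^{-2}\omega_*^{1+\theta}\,.
\]
In particular, at the critical point,
\[
L^{-4+\theta}\lesssim\gap(L,0)\lesssim L^{-3-\theta}\,.
\]
\end{thm}

\begin{remark}
In the hydrodynamic range $|q|\le m=1/\xi$ we have $\omega_q\asymp1/\xi$. There, both coefficients lie between $c\,\xi^\theta$ and $C\xi^{1-\theta}$, uniformly in $L$. The collective diffusivity $1/(|q|^2\tau(q))$ lies between $c\,\xi^{-2+\theta}$ and $C\xi^{-1-\theta}$. Thus the law $\xi^{-2}$ of the equation without flow fails by a power of $\xi$, and so does the Stokes--Einstein law $\xi^{-1}$ computed with the bare viscosity.
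\end{remark}

\begin{remark}
The time $\tau(q)$ is also the value of a velocity control problem. Consider feedback fluxes $\mathbf j(\varphi)$ and feedback velocities $\sum_\alpha v_\alpha(\varphi)\sigma_\alpha$ which tilt $\gamma$ infinitesimally in the direction $\zeta_q$, meaning that
\[
\int\Big[(\bar{\mathbf j},\nabla DG)+\sum_\alpha\bar v_\alpha V_\alpha G\Big]\d\gamma=\ip{\zeta_q}G\qquad\forall\,G\in\sP\,.
\]
By orthogonal projection, the least cost $\int[\norm{\mathbf j}_{L^2(\OO)}^2+\sum_\alpha|v_\alpha|^2]\,\d\gamma$ is $\tau(q)$. With no velocity it is $\eps_q^{-2}$. So \eqref{mob} measures what optimal stirring saves.
\end{remark}

\section{Construction of the dynamics}
\label{sec:WP}
In this section we estimate the convection term in Fock space and prove Theorem~\ref{thm1}.

\subsection{The convection operator}
On $\sP$ let $a_p:=\partial/\partial\zeta_p$. Gaussian integration by parts gives $a_p^*=\zeta_p-a_{-p}$, so that $[a_p,a_q^*]=\delta_{pq}$ and $[a_p,a_q]=0$. The finite products $\prod_p(a_p^*)^{n_p}1$ span $\sP$ and form an orthogonal basis of $L^2(\gamma)$; see \cite{Jan}. We say that such a vector has $n_p$ quanta at $p$. The operators
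\[
\cN:=\sum_pa_p^*a_p\,,\qquad\cK:=\sum_p\omega_pa_p^*a_p\,,\qquad\mathcal L_0:=\sum_p\eps_p^2a_p^*a_p
\]
are diagonal in this basis, and
\[
\cE_0(F)=\sum_p\eps_p^2\norm{a_pF}^2=\ip F{\mathcal L_0F}\,.
\]
We use this formula to define $\cE_0$ on all of $L^2(\gamma)$. The operator $\mathcal L_0$ has compact resolvent, and its kernel consists of the constants.

Let $P_K$ be the spectral projection onto $\{\cK\le K\}$. Its range is a finite-dimensional space of polynomials, which involve only modes with $\omega_p\le K$.

Let $\sU$ be the Hilbert space of families $U=(U_k)_{k\in\Gamma}$, where $U_k\in L^2(\gamma;\mathbb C^3)$ and $k\cdot U_k=0$, with $\norm U^2:=\int_k\norm{U_k}^2$. On $\sU$ we use the orthogonal projections
\[
(Q_KU)_k:=\mathbf 1_{\{|k|\le K\}}P_KU_k\,,
\]
which increase to the identity as $K\to\infty$.

For a unit vector $e\perp k$, consider the complex mode $\sigma=|\OO|^{-1/2}|k|^{-1}e\,e^{ik\cdot x}$. Expanding in Fourier series gives $(DF,\sigma\cdot\nabla\varphi)=i|\OO|^{-1/2}e\cdot A_kF$, where
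\[
A_k:=\sum_{q\ne k}t_k(q)\,\zeta_{q-k}\,a_q\,,\qquad t_k(q):=\frac{q^\perp}{|k|}\,\frac{\omega_q}{\omega_{q-k}}\,,
\]
and $q^\perp$ is the component of $q$ orthogonal to $k$. These complex modes are a unitary rearrangement of the $\sigma_\alpha$. Hence, with $AF:=(A_kF)_k$,
\[
\cE(F)=\cE_0(F)+\norm{AF}^2\,,\qquad\sum_\beta\norm{V_\beta F-\delta_{\alpha\beta}}^2=\norm{AF-U^\alpha}^2\,.
\]
Here $U^\alpha\in\sU$ is a deterministic unit vector supported on the two wave vectors of $\sigma_\alpha$.

Since $\zeta_p=a_p^*+a_{-p}$, we have $A_k=A_k^0+A_k^-$ with
\[
A_k^0:=\sum_qt_k(q)\,a^*_{q-k}a_q\,,\qquad A_k^-:=\sum_{p+q=k}s(p,q)\,a_pa_q\,.
\]
The kernel of $A^-_k$ has been symmetrised. Writing $\hat k=k/|k|$ and $r=(q-p)/2$, and noting that $q^\perp=-p^\perp=r^\perp$ and $\omega_q^2-\omega_p^2=2k\cdot r$, we find
\begin{equation}\label{s}
s(p,q)=\frac{t_k(p)+t_k(q)}2=\frac{(\hat k\cdot r)\,r^\perp}{\omega_p\omega_q}\,,\qquad
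|s(p,q)|\le\frac{|p||q|}{\omega_p\omega_q}\le1\,.
\end{equation}
The bound follows from $|r^\perp|\le|p|\wedge|q|$ and $|r|\le|p|\vee|q|$. Similarly, $|q^\perp|\le|q|\wedge|q-k|$ gives
\begin{equation}\label{t}
|t_k(q)|\le\frac{\eps_q}{|k|\,(\omega_{q-k}\vee|q|)}\lesssim\frac{\eps_q}{|k|\,(|k|+\omega_q)}\,.
\end{equation}
We shall often use the following rule:
\begin{equation}\label{rule}
A_k^0\text{ changes }\cK\text{ by at most }|k|\,,\qquad\text{the term }a_pa_q\text{ of }A_k^-\text{ lowers }\cK\text{ by }\omega_p+\omega_q\ge\omega_k\,.
\end{equation}

\subsection{Uniform estimates}
\begin{lem}\label{lem:est}
Let $G\in\sP$ and $K,\rho>0$. If $\cN G=nG$, then
\begin{equation}\label{e0}
\norm{A^0G}^2+\norm{A^-G}^2\lesssim n\,\omega_*^{-1}\,\cE_0(G)\,.
\end{equation}
If $G=P_KG$, then
\begin{align}
\label{e1}
\int_{|k|\ge\rho}\norm{A_kG}^2&\lesssim(\rho^{-1}+K\rho^{-2})\,\cE_0(G)\,,\\
\label{e2}
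\norm{(1-Q_\rho)AG}^2&\lesssim\rho^{-1}\cE_0(G)\qquad\text{if }\rho\ge2K\,,\\
\label{e3}
\norm{AG}^2&\lesssim K^3\norm G^2\,,\qquad\cE_0(G)\le K^4\norm G^2\,.
\end{align}
If in addition $P_{K/2}G=0$, then
\begin{equation}\label{e4}
\int_k\norm{P_{K/4}A_k^-G}^2\lesssim K^{-1}\cE_0(G)\,.
\end{equation}
\end{lem}

\begin{proof}
\emph{The part $A^0$.} From \eqref{t} and \eqref{sums} we obtain
\begin{equation}\label{t1}
\int_{|k|\ge\rho}|t_k(q)|^2\lesssim\frac{\eps_q^2}\rho\,,\qquad
\int_{|k|\ge\rho}\frac{|t_k(q)|^2}{\omega_{q-k}}\lesssim\frac{\eps_q^2}{\rho^2}\,.
\end{equation}
For the second bound, separate the regions $|q-k|\le\rho$ and $|q-k|>\rho$. When $|k|\le\omega_q/2$ we have $\omega_{q-k}\ge\omega_q/2$ and $|t_k(q)|\lesssim\eps_q/(|k|\omega_q)$. Together with \eqref{t1} for $\rho=\omega_q/2$, this yields
\begin{equation}\label{t2}
\int_k|t_k(q)|^2\lesssim\frac{\eps_q^2}{\omega_q}\,,\qquad
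\int_k\frac{|t_k(q)|^2}{\omega_{q-k}}\lesssim\frac{\eps_q^2}{\omega_q^2}\,.
\end{equation}
For finitely many polynomials $\psi_p$ and any weights $w_p>0$, the commutation relations and Young's inequality give
\begin{equation}\label{ccr}
\begin{split}
\Big\|\sum_pa_p^*\psi_p\Big\|^2&=\sum_p\norm{\psi_p}^2+\sum_{p,p'}\ip{a_{p'}\psi_p}{a_p\psi_{p'}}\\
&\le\sum_p\Big(\norm{\psi_p}^2+\frac1{w_p}\sum_{p'}w_{p'}\norm{a_{p'}\psi_p}^2\Big)\,.
\end{split}
\end{equation}
Take $\psi_{q-k}=t_k(q)a_qG$. If $\cN G=nG$, the choice $w=1$ and \eqref{t2} prove \eqref{e0} for $A^0$. If $G=P_KG$, the choice $w=\omega$ gives
\[
\norm{A_k^0G}^2\le\sum_q\Big(1+\frac K{\omega_{q-k}}\Big)|t_k(q)|^2\norm{a_qG}^2\,.
\]
By \eqref{t1}, this proves \eqref{e1} for $A^0$. Only modes with $\omega_q\le K$ occur in the sum, so \eqref{t2} also gives
\[
\norm{A^0G}^2\lesssim K\sum_q\omega_q^2\norm{a_qG}^2\le K^3\norm G^2\,.
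\]

\emph{The part $A^-$.} By symmetry it is enough to consider pairs with $\omega_p\le\omega_q$. For them, \eqref{s} gives $|s(p,q)|^2\le\eps_q^2\omega_q^{-4}$. For a set $\mathcal S$ of such pairs and weights $w(p,q)>0$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{cs}
\int_k\Big(\sum_{\substack{p+q=k\\(p,q)\in\mathcal S}}|s|\,\norm{a_pa_qG}\Big)^2
\le\Big(\sup_k\int_{p:\,(p,k-p)\in\mathcal S}\frac{|s|^2}w\Big)\sum_{p,q}w\,\norm{a_pa_qG}^2\,.
\end{equation}
We make three choices.
\begin{itemize}
\item Let $\cN G=nG$, let $\mathcal S$ consist of all pairs, and let $w=\eps_q^2$. The first factor is at most $\int_p\omega_p^{-4}\lesssim\omega_*^{-1}$ and the second is at most $n\,\cE_0(G)$. This completes \eqref{e0}.
\item Let $G=P_KG$, $\mathcal S=\{\omega_q\le K\}$ and $w=\omega_p\omega_q$. The first factor is at most $\int_{|p|\le K}|p|^{-2}\lesssim K$ and the second is at most $K^2\norm G^2$. This completes the first bound in \eqref{e3}.
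\item Let $G=P_KG$, $\mathcal S=\{\omega_q\ge\rho/2\}$ and $w=\eps_q^2\omega_p$. The first factor is $\lesssim\int_p|p|^{-1}(|p|\vee\rho)^{-4}\lesssim\rho^{-2}$ and the second is at most $K\cE_0(G)$. Since $|k|\ge\rho$ forces $\omega_q\ge\rho/2$, this completes \eqref{e1}.
\end{itemize}
If $P_{K/2}G=0$, then $P_{K/4}a_pa_qG=0$ unless $\omega_p+\omega_q>K/4$. So the third choice, with $\rho=K/4$, proves \eqref{e4}.

The second bound in \eqref{e3} follows from $\mathcal L_0\le\cK^4$. Finally, if $\rho\ge2K$ and $|k|\le\rho/2$, then $A_kG=P_\rho A_kG$ by \eqref{rule}. Hence \eqref{e2} follows from \eqref{e1} applied with $\rho/2$.
\end{proof}

\subsection{The limit form}\label{ssec:form}
Write $F=\sum_nF_n$ with $\cN F_n=nF_n$. If $\cE_0(F)<\infty$, then \eqref{e0} allows us to define by continuity
\[
(AF)_n:=A^0F_n+A^-F_{n+2}\in\sU\,.
\]
Each $(AF)_n$ depends continuously on $F$ with respect to $\cE_0$, and these elements of $\sU$ are mutually orthogonal. Set
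\[
\sD:=\Big\{F\in L^2(\gamma):\ \cE_0(F)<\infty\,,\ \sum_n\norm{(AF)_n}^2<\infty\Big\}\,.
\]
By Fatou's lemma, $\cE(F)=\cE_0(F)+\norm{AF}^2$ is a closed form on $\sD$, and $\sP\subset\sD$ by \eqref{e0}.

We claim that $\sP$ is dense in $\sD$, so that $\sD$ is the space of Theorem~\ref{thm1}. Let $\chi_j(n)$ equal $1$ for $n\le j$, vanish for $n\ge2j$, and be affine in between. For $F\in\sD$,
\[
(A\chi_j(\cN)F)_n=\chi_j(n)(AF)_n+\big(\chi_j(n+2)-\chi_j(n)\big)A^-F_{n+2}\,.
\]
By \eqref{e0}, the squared norms of the last terms add up to $\lesssim j^{-1}\omega_*^{-1}\cE_0(F)$. Hence $\chi_j(\cN)F\to F$ in $\sD$. Each $\chi_j(\cN)F$ has finitely many chaos components, so \eqref{e0} shows that it can be approximated in $\sD$ by polynomials. This proves the claim.

\subsection{Approximation}
Let $E_N$ be the conditional expectation given $\Pi_N\varphi$. We regard $L^2(\gamma_N)$ as its range. The linear vector field $\varphi\mapsto\Pi_N(\sigma_\alpha\cdot\nabla\varphi)$ on $H_N$ is skew-symmetric in $L^2(\OO)$. Therefore the convection terms in \eqref{gal} drop out of It\^o's formula for $\norm{\varphi^N}^2_{L^2(\OO)}$. Since $(\Delta\mu^N,\varphi^N)\le0$, the local solution of \eqref{gal} does not explode.

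Let $V_\alpha^N$ be the derivative along this vector field. The field has zero divergence, so the adjoint of $V_\alpha^N$ in $L^2(\gamma_N)$ is $-V_\alpha^N+V_\alpha^N\mathcal H$, where $V_\alpha^N\mathcal H=(\mu\nabla\varphi,\sigma_\alpha)$. The generator of \eqref{gal} is thus
\[
\sL_N=-\mathcal L_0+\sum_\alpha\big((V^N_\alpha)^2-(V^N_\alpha\mathcal H)V_\alpha^N\big)=-\mathcal L_0-\sum_\alpha(V_\alpha^N)^*V_\alpha^N\,.
\]
It is elliptic and symmetric, with smooth coefficients. By the standard theory of such non-explosive diffusions \cite{FOT}, $\gamma_N$ is reversible, and the Dirichlet form is the closure on $C_c^\infty(H_N)$ of
\[
\cE^N(F):=\cE_0(F)+\sum_\alpha\norm{V_\alpha^NF}^2=:\cE_0(F)+\norm{A^NF}^2\,.
\]
Here $A^NF\in\sU$ is obtained from $(V_\alpha^NF)_\alpha$ by the same unitary rearrangement as before. A cut-off argument shows that the domain $\sD_N$ of this form contains the polynomials on $H_N$. For these, $A^NG=E_NAG$.

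\begin{lem}\label{lem:weak}
Let $F^N\in\sD_N$, with $\norm{F^N}^2+\cE^N(F^N)$ bounded as $N\to\infty$. Along a subsequence, $F^N\to F$ in $L^2(\gamma)$ for some $F\in\sD$, $A^NF^N\rightharpoonup AF$ in $\sU$, and $\cE^N(F^N,G)\to\cE(F,G)$ for every $G\in\sP$.
\end{lem}

\begin{proof}
Since $\mathcal L_0$ has compact resolvent, we may assume that $F^N\to F$ strongly in $L^2(\gamma)$ and weakly with respect to $\cE_0$. We may also assume that $A^NF^N\rightharpoonup U$ in $\sU$.

Let $U'\in\sU$ have finitely many nonzero components, all polynomial, and take $N$ so large that $U'=E_NU'$. We claim that
\[
\ip{A^NG}{U'}=\sum_n\ip{(AG)_n}{U'}\qquad\forall\,G\in\sD_N\,,
\]
where the sum is finite. This holds for polynomials on $H_N$. The left-hand side is continuous in $L^2(\gamma_N)$, by integration by parts, and the right-hand side is continuous with respect to $\cE_0$. So it holds on $\sD_N$.

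Taking $G=F^N$ and passing to the limit shows that the chaos components of $U$ are the $(AF)_n$. Hence $F\in\sD$ and $U=AF$. For $G\in\sP$ we have $A^NG=E_NAG\to AG$ strongly, which gives the last assertion.
\end{proof}

\subsection{Passage to the limit}
Let $h\in L^2(\gamma)$, and apply Lemma~\ref{lem:weak} to $F^N:=(1-\sL_N)^{-1}E_Nh$. Every limit point $F$ satisfies $\ip FG+\cE(F,G)=\ip hG$ for all $G\in\sP$. Since $\sP$ is dense in $\sD$, it follows that $F=(1-\sL)^{-1}h$. Thus the resolvents converge strongly, and by functional calculus $T_t^N:=e^{t\sL_N}E_N\to e^{t\sL}$ strongly for $t>0$.

For bounded continuous functions $f_i$ of finitely many modes, times $0<t_1<\dots<t_n$, and large $N$,
\[
\E\prod_{i=1}^nf_i(\varphi^N(t_i))=\ip\varrho{T^N_{t_1}f_1T^N_{t_2-t_1}f_2\cdots T^N_{t_n-t_{n-1}}f_n}\,.
\]
So the finite-dimensional distributions converge to those of a Markov process with semigroup $e^{t\sL}$.

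To prove tightness, assume first that $\varrho=1$. We use the forward--backward decomposition of Lyons \& Zheng \cite{LZ}. The time reversal of $\varphi^N$ on $[0,T]$ has the same law as $\varphi^N$. Combining It\^o's formulas for the two processes cancels the drifts. It expresses an increment of $\zeta_q(\varphi^N)$ as the half-sum of a forward and a backward martingale increment. The densities of their brackets are at most
\[
2\eps_q^2+2\int_{k:\,|q-k|\le N}|t_k(q)|^2|\zeta_{q-k}|^2\,,
\]
which has $L^4(\gamma)$-norm $\lesssim(1+\omega_*^{-1})\eps_q^2$ by \eqref{t2}. The Burkholder--Davis--Gundy and Minkowski inequalities, together with $\sum_q|q|^{2-11/2}<\infty$, give
\[
\E\norm{\varphi^N(t)-\varphi^N(t')}_{H^{-11/4}(\OO)}^8\le C_{L,m}|t-t'|^4\,.
\]
Kolmogorov's criterion then yields tightness in $C^0([0,T];H^{-3}(\OO))$. For general $\varrho$, the probability of any event is at most $\norm\varrho$ times the square root of its stationary probability, so tightness persists.

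It remains to prove \eqref{GK}, for which we follow the martingale approximation of \cite{KV}. Let $F^N\in\sD_N$ be the real, zero-mean minimiser of $\cE_0(F)+\norm{A^NF-U^\alpha}^2$. It exists because $\mathcal L_0$ has a spectral gap. Its Euler--Lagrange equation is
\[
\cE^N(F^N,G)=\ip{U^\alpha}{A^NG}\quad\forall\,G\in\sD_N\,,\qquad\text{that is,}\qquad-\sL_NF^N=(\mu\nabla\varphi,\sigma_\alpha)\,.
\]
Hence $F^N$ is smooth, and It\^o's formula gives
\[
\d\big(Y_\alpha^N+F^N(\varphi^N)\big)=\sqrt2\,(DF^N,\div\d W)-\sqrt2\sum_\beta(V_\beta^NF^N-\delta_{\alpha\beta})\,\d B_\beta\,.
\]
By stationarity, the inner limit in \eqref{GK} equals the minimum value, which is $1-\ip{U^\alpha}{A^NF^N}$. Since $\cE^N(F^N)\le1$, Lemma~\ref{lem:weak} applies. Every limit point $F$ solves $\cE(F,G)=\ip{U^\alpha}{AG}$ for $G\in\sP$, and so it is the zero-mean minimiser in \eqref{GK}. The minimum values converge to $1-\ip{U^\alpha}{AF}$, which is the right-hand side of \eqref{GK}. Theorem~\ref{thm1} is proved.

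\section{Multiscale estimates}
\label{sec:multi}
This section contains the core of the argument. We prove that a small power of $K$ is gained when either a gradient or an optimal velocity is projected onto the scales below $K$.

\subsection{Hole filling}
We need the following variant, with tails, of the device of \cite{Wid}.

\begin{lem}\label{lem:hole}
For every $C_0\ge1$ there exist $\theta\in(0,1/2)$ and $C\ge1$ with the following property. Let $K>0$, and let $(S_n)_{n\ge0}$ be a nondecreasing sequence in $[0,1]$ such that
\begin{equation}\label{hole}
S_n^{1/2}\le C_0\Big[(2^nK)^{1/2}+\sum_{j\ge1}2^{-j/2}(S_{n+j}-S_{n+j-1})^{1/2}\Big]\qquad\forall\,n\ge0\,.
\end{equation}
Then $S_0\le CK^\theta$.
\end{lem}

\begin{proof}
Square \eqref{hole}, and use the Cauchy--Schwarz inequality and $S_{n+j-1}\ge S_n$. With $c:=\sum_{j\ge1}2^{-j/2}$ and some $C_1=C_1(C_0)\ge1$, we obtain
\[
(1+C_1c)\,S_n\le C_12^nK+C_1\sum_{j\ge1}2^{-j/2}S_{n+j}\,.
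\]
Choose $\theta\in(0,1/2)$ so small that
\[
\vartheta:=\frac{C_1}{1+C_1c}\sum_{j\ge1}2^{-j/2+j\theta}<1\,.
\]
The number $M:=\sup_nS_n(2^nK)^{-\theta}$ is finite. If $2^nK\ge1$, the $n$-th term of this supremum is at most $1$. Otherwise it is at most $C_1+\vartheta M$. Hence $M\le C_1/(1-\vartheta)$.
\end{proof}

From now on, $\theta$ is the exponent given by Lemma~\ref{lem:hole} for the larger of the two absolute constants $C_0$ found below.

\subsection{An estimate of the gradient}
\begin{prop}\label{propA}
For every $K\ge\omega_*$ and $F\in\sD$,
\[
\cE_0(P_KF)\lesssim K^\theta\Big(\cE_0(F)+\int_{|k|\ge4K}\norm{A_kF}^2\Big)\,.
\]
\end{prop}

\begin{proof}
By density we may assume that $F\in\sP$. Set
\[
G:=P_KF\,,\qquad\Sigma:=\{k\in\Gamma:4K\le|k|\le8K\}\,.
\]

We first show that the force exerted by $G$ at the wave vectors in $\Sigma$ controls $\cE_0(G)$. Let $k\in\Sigma$. By \eqref{rule}, $A_k^-G=0$. In $A_k^0G$ only modes with $\omega_q\le K$ are annihilated. The created modes satisfy $|q-k|\ge3K$, so they do not occur in $G$. The double sum in \eqref{ccr} therefore vanishes. Since $\omega_{q-k}\le9K$, we obtain
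\[
\norm{A_kG}^2=\sum_q|t_k(q)|^2\norm{a_qG}^2\gtrsim K^{-4}\sum_q\Big(1-\frac{(\hat k\cdot q)^2}{|q|^2}\Big)\eps_q^2\norm{a_qG}^2\,.
\]
By cubic symmetry, the average over $\Sigma$ of the bracket is $2/3$. Moreover, the annulus defining $\Sigma$ contains a ball of radius $2K$, so that $\int_{k\in\Sigma}1\gtrsim K^3$. It follows that
\begin{equation}\label{coer}
\cE_0(G)\lesssim K\int_{k\in\Sigma}\norm{A_kG}^2\,.
\end{equation}

Next we bound the part of this force that the smaller scales can screen. Write $F=G+\sum_{j\ge1}R_j$, where $R_j:=(P_{2^jK}-P_{2^{j-1}K})F$. For $k\in\Sigma$, rule \eqref{rule} gives $A_kG=P_{9K}A_kG$, and hence
\begin{equation}\label{split}
A_kG=P_{9K}A_kF-\sum_{j\ge1}P_{9K}A_kR_j\,.
\end{equation}
We claim that
\begin{equation}\label{screen}
\int_{k\in\Sigma}\norm{P_{9K}A_kR_j}^2\lesssim(2^jK)^{-1}\cE_0(R_j)\,.
\end{equation}
For $j\le5$, this is \eqref{e1} with $\rho=4K$. For $j\ge6$ we have $\cK>32K$ on $R_j$, so that $P_{9K}A_k^0R_j=0$ by \eqref{rule}. Since also $9K\le2^jK/4$, the claim follows from \eqref{e4}.

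Combining \eqref{coer}--\eqref{screen}, we arrive at
\begin{equation}\label{caccA}
\cE_0(P_KF)^{1/2}\lesssim K^{1/2}\Big(\int_{|k|\ge4K}\norm{A_kF}^2\Big)^{1/2}+\sum_{j\ge1}2^{-j/2}\cE_0(R_j)^{1/2}\,.
\end{equation}
Now normalise the bracket in the statement to one, and put $S_n:=\cE_0(P_{2^nK}F)$. As $\mathcal L_0$ commutes with $\cK$, we have $\cE_0(R_j)=S_j-S_{j-1}$. Thus \eqref{caccA}, with $2^nK$ in place of $K$, is \eqref{hole}. Lemma~\ref{lem:hole} concludes the proof.
\end{proof}

\subsection{A dual estimate of the velocity}
\begin{prop}\label{propB}
Let $K\ge\omega_*$. Suppose that $F\in\sD$ and $U\in\sU$ satisfy
\begin{equation}\label{harm}
\cE_0(F,\Phi)+\ip U{A\Phi}=0\qquad\text{for all }\Phi\in\sP\text{ with }P_K\Phi=0\,.
\end{equation}
Then
\[
\norm{Q_KU}^2\lesssim K^\theta\big(\cE_0(F)+\norm U^2\big)\,.
\]
\end{prop}

\begin{proof}
We test \eqref{harm} with the pairs of quanta that the velocity $Q_KU$ creates just above the scale $K$. For $k\in\Gamma$ with $|k|\le K$, let
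\[
\Sigma_k:=\{(p,q)\in\Gamma^2:\ p+q=k\,,\ 3K\le|q-p|/2\le8K\}\,,
\]
and define the polynomial
\[
\Phi:=\int_{|k|\le K}\ \sum_{(p,q)\in\Sigma_k}a_p^*a_q^*\;s(p,q)\cdot P_KU_k\,.
\]
Pairs in $\Sigma_k$ satisfy $p\ne q$ and $|p|,|q|\ge5K/2$. Since $m\le K$, they also satisfy $\omega_p,\omega_q\le9K$. So $5K\le\cK\le19K$ on $\Phi$. Each basis vector occurring in $\Phi$ has exactly two quanta of modulus larger than $K$, and these form a pair of some $\Sigma_k$.

Distinct unordered pairs thus give orthogonal terms, whence
\[
\norm\Phi^2=2\int_{|k|\le K}\ \int_{p:\,(p,k-p)\in\Sigma_k}\norm{s(p,k-p)\cdot P_KU_k}^2\,.
\]
Let $e\perp k$ be a real unit vector. The ball of centre $4K(e+\hat k)$ and radius $2K$ lies in $\{3K\le|r|\le8K\}$, and on it $e\cdot r\ge2K$ and $\hat k\cdot r\ge2K$. If $r=(q-p)/2$ belongs to this ball, \eqref{s} gives $e\cdot s(p,q)\ge4/81$. Hence the real symmetric matrix $\int_{p:\,(p,k-p)\in\Sigma_k}s\otimes s$ is $\gtrsim K^3$ on the plane $k^\perp$. Therefore
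\begin{equation}\label{coerB}
\norm\Phi^2\gtrsim K^3\norm{Q_KU}^2\,.
\end{equation}

For $|k|\le K$ we have $P_KA_k^0\Phi=0$ by \eqref{rule}. Also, if $p+q=k$, then $P_Ka_pa_q\Phi=0$ unless $(p,q)\in\Sigma_k$, because both large quanta must be removed. Consequently,
\begin{equation}\label{ident}
\ip{Q_KU}{A\Phi}=\int_{|k|\le K}\ \sum_{(p,q)\in\Sigma_k}\ip{a_p^*a_q^*\,s(p,q)\cdot P_KU_k}\Phi=\norm\Phi^2\,.
\end{equation}

Set $Z_j:=Q_{2^jK}-Q_{2^{j-1}K}$ for $j\ge1$. Since $\Phi=P_{19K}\Phi$, Lemma~\ref{lem:est} gives
\[
\cE_0(\Phi)\lesssim K^4\norm\Phi^2\,,\qquad\norm{Z_jA\Phi}^2\lesssim2^{-j}K^3\norm\Phi^2\,.
\]
For the second bound we use \eqref{e3} if $j\le6$, and \eqref{e2} with $\rho=2^{j-1}K\ge38K$ if $j\ge7$. Now \eqref{harm} and \eqref{ident} yield
\begin{align*}
\norm\Phi^2&=-\cE_0(F,\Phi)-\sum_{j\ge1}\ip{Z_jU}{Z_jA\Phi}\\
&\lesssim K^{3/2}\norm\Phi\Big(K^{1/2}\cE_0(F)^{1/2}+\sum_{j\ge1}2^{-j/2}\norm{Z_jU}\Big)\,.
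\end{align*}
By \eqref{coerB}, we conclude that
\begin{equation}\label{caccB}
\norm{Q_KU}\lesssim K^{1/2}\cE_0(F)^{1/2}+\sum_{j\ge1}2^{-j/2}\norm{Z_jU}\,.
\end{equation}
Hypothesis \eqref{harm} remains true when $K$ is increased. Normalise $\cE_0(F)+\norm U^2=1$, and put $S_n:=\norm{Q_{2^nK}U}^2$. Then \eqref{caccB}, with $2^nK$ in place of $K$, is \eqref{hole}. Lemma~\ref{lem:hole} applies once more.
\end{proof}

\section{Transport coefficients and spectral gap}
\label{sec:coef}
We finally prove Theorems~\ref{thm2} and~\ref{thm3}. In the first two subsections we fix $q\in\Gamma$ with $|q|\le1$ and write $K_j:=2^j\omega_q$. Note that $\omega_*\le\omega_q\le\sqrt2$.

\subsection{Mobility}
Let $F:=(-\sL)^{-1}\zeta_q$. Then $\cE(F,G)=\ip{\zeta_q}G$ for all $G\in\sD$, and $\tau(q)=\ip{\zeta_q}F=\cE(F)$.

The function $\zeta_q=a_q^*1$ is a unit basis vector, with $\cK=\omega_q$ and $\mathcal L_0=\eps_q^2$. Hence Proposition~\ref{propA} gives
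\[
\eps_q^2\,\tau(q)^2=\eps_q^2\,|\ip{\zeta_q}F|^2\le\cE_0(P_{\omega_q}F)\lesssim\omega_q^\theta\,\tau(q)\,.
\]
This is the lower bound in \eqref{mob}.

For the upper bound, set $U:=AF$. The pair $(F,U)$ satisfies \eqref{harm} for every $K\ge\omega_q$. So Proposition~\ref{propB} gives $\norm{Q_{K_j}U}^2\lesssim K_j^\theta\tau(q)$ for $j\ge0$. By \eqref{t2} and \eqref{e2},
\[
\norm{A\zeta_q}^2\lesssim\eps_q^2K_1^{-1}\,,\qquad\norm{(1-Q_{K_{j-1}})A\zeta_q}^2\lesssim\eps_q^2K_j^{-1}\quad(j\ge2)\,.
\]
Take $G=\zeta_q$ in the equation for $F$, and decompose the identity of $\sU$ as $Q_{K_1}+\sum_{j\ge2}(Q_{K_j}-Q_{K_{j-1}})$. We obtain
\[
1=\cE_0(F,\zeta_q)+\ip U{A\zeta_q}\lesssim\eps_q\tau(q)^{1/2}\Big(1+\sum_{j\ge1}K_j^{(\theta-1)/2}\Big)\lesssim\eps_q\tau(q)^{1/2}\omega_q^{(\theta-1)/2}\,.
\]
Thus $\lambda(q)\lesssim\omega_q^{\theta-1}$, and \eqref{mob} is proved.

\subsection{Viscosity}
Let $\sigma_\alpha$ have wave vectors $\pm q$. Let $F$ be a minimiser in \eqref{GK}, let $\nu=1/\eta_\alpha\le1$ be the minimum, and set $U:=AF-U^\alpha$. The Euler--Lagrange equation says that \eqref{harm} holds for every $\Phi\in\sD$. Choosing $\Phi=F$, we get
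\begin{equation}\label{nu}
\nu=\cE_0(F)+\norm U^2=-\ip U{U^\alpha}=1-\ip{AF}{U^\alpha}\,.
\end{equation}
Since $U^\alpha=Q_{\omega_q}U^\alpha$ is a unit vector, Proposition~\ref{propB} gives
\[
\nu\le\norm{Q_{\omega_q}U}\lesssim(\omega_q^\theta\nu)^{1/2}\,.
\]
This is the lower bound in \eqref{visc}.

For the upper bound, recall that $U^\alpha$ is deterministic, so only $A^-$ contributes to $\ip{AF}{U^\alpha}$. By \eqref{rule}, the component $P_{K_{-1}}F$ does not contribute. For $j\ge0$, let $R_j:=(P_{K_j}-P_{K_{j-1}})F$. By \eqref{e4},
\[
|\ip{AR_j}{U^\alpha}|\lesssim K_j^{-1/2}\cE_0(R_j)^{1/2}\,.
\]
Moreover, $A_kF=U_k$ whenever $|k|>|q|$. Hence Proposition~\ref{propA} and \eqref{nu} give
\[
\cE_0(R_j)\le\cE_0(P_{K_j}F)\lesssim K_j^\theta\,\nu\,.
\]
The functional $F\mapsto\ip{AF}{U^\alpha}$ is continuous with respect to $\cE_0$, so we may sum over $j$. Using \eqref{nu} and $\nu\le\nu^{1/2}$, we find
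\[
1\le\nu+|\ip{AF}{U^\alpha}|\lesssim\nu^{1/2}\Big(1+\sum_{j\ge0}K_j^{(\theta-1)/2}\Big)\lesssim\nu^{1/2}\omega_q^{(\theta-1)/2}\,.
\]
Thus $\eta_\alpha\lesssim\omega_q^{\theta-1}$, which completes the proof of Theorem~\ref{thm2}.

\subsection{Spectral gap}
Take $q\in\Gamma$ with $|q|=1/L$, so that $\omega_q=\omega_*$. The spectral theorem gives $\tau(q)\le1/\gap(L,m)$. By \eqref{mob},
\[
\gap(L,m)\le\eps_q^2\,\lambda(q)\lesssim L^{-2}\omega_*^{1+\theta}\,.
\]

Conversely, let $F\in\sD$ have zero mean, and now write $K_j:=2^j\omega_*$. The range of $P_{K_{-1}}$ consists of the constants. Hence $F=\sum_{j\ge0}R_j$, with $R_j:=(P_{K_j}-P_{K_{j-1}})F$. The inequality $\eps_p^2\ge L^{-2}\omega_*\omega_p$ means that $\mathcal L_0\ge L^{-2}\omega_*\cK$. Together with Proposition~\ref{propA}, this gives
\[
\norm F^2=\sum_{j\ge0}\norm{R_j}^2\le\frac{2L^2}{\omega_*}\sum_{j\ge0}\frac{\cE_0(R_j)}{K_j}
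\lesssim\frac{L^2}{\omega_*}\sum_{j\ge0}K_j^{\theta-1}\,\cE(F)\lesssim L^2\omega_*^{\theta-2}\,\cE(F)\,.
\]
Therefore $\gap(L,m)\gtrsim L^{-2}\omega_*^{2-\theta}$, and Theorem~\ref{thm3} is proved.

\begin{thebibliography}{99}

\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115, 2024.

\bibitem{Bau} S.~Bau, G.~Chiusole, S.~Geiss, K.~Klioba, and T.~Werner. The stochastic Cahn--Hilliard equation in critical spaces. arXiv:2608.21014, 2026.

\bibitem{BMZ} R.~F. Berg, M.~R. Moldover, and G.~A. Zimmerli. Viscoelasticity of xenon near the critical point. {\em Phys. Rev. Lett.}, 82:920--923, 1999.

\bibitem{BNT} Z.~Brze\'zniak, A.~Ndongmo Ngana, and T.~Tachim Medjo. On a stochastic Cahn--Hilliard--Brinkman model. arXiv:2601.06698, 2026.

\bibitem{CH} J.~W. Cahn and J.~E. Hilliard. Free energy of a nonuniform system. I. Interfacial free energy. {\em J. Chem. Phys.}, 28:258--267, 1958.

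\bibitem{CET} G.~Cannizzaro, D.~Erhard, and F.~Toninelli. The stationary AKPZ equation: logarithmic superdiffusivity. {\em Comm. Pure Appl. Math.}, 76:3044--3103, 2023.

\bibitem{Cook} H.~E. Cook. Brownian motion in spinodal decomposition. {\em Acta Metall.}, 18:297--306, 1970.

\bibitem{DPD} G.~Da Prato and A.~Debussche. Stochastic Cahn--Hilliard equation. {\em Nonlinear Anal.}, 26:241--263, 1996.

\bibitem{FFIT} Y.~Feng, Y.~Feng, G.~Iyer, and J.-L. Thiffeault. Phase separation in the advective Cahn--Hilliard equation. {\em J. Nonlinear Sci.}, 30:2821--2845, 2020.

\bibitem{Fer} R.~A. Ferrell. Decoupled-mode dynamical scaling theory of the binary-liquid phase transition. {\em Phys. Rev. Lett.}, 24:1169--1172, 1970.

\bibitem{FOT} M.~Fukushima, Y.~Oshima, and M.~Takeda. {\em Dirichlet forms and symmetric Markov processes}. De Gruyter, Berlin, second edition, 2011.

\bibitem{Gha} J.~Ghafari. Paracontrolled approach to the stochastic Cahn--Hilliard equation. arXiv:2609.02197, 2026.

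\bibitem{GP} M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the stochastic Burgers equation. {\em Probab. Theory Related Fields}, 178:1067--1124, 2020.

\bibitem{HH} P.~C. Hohenberg and B.~I. Halperin. Theory of dynamic critical phenomena. {\em Rev. Mod. Phys.}, 49:435--479, 1977.

\bibitem{Jan} S.~Janson. {\em Gaussian Hilbert spaces}. Cambridge University Press, 1997.

\bibitem{KS} L.~P. Kadanoff and J.~Swift. Transport coefficients near the liquid-gas critical point. {\em Phys. Rev.}, 166:89--101, 1968.

\bibitem{Kaw} K.~Kawasaki. Kinetic equations and time correlation functions of critical fluctuations. {\em Ann. Physics}, 61:1--56, 1970.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. {\em Comm. Math. Phys.}, 104:1--19, 1986.

\bibitem{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. {\em Comm. Math. Phys.}, 244:455--481, 2004.

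\bibitem{LRY} C.~Landim, J.~A. Ram\'irez, and H.-T. Yau. Superdiffusivity of two dimensional lattice gas models. {\em J. Stat. Phys.}, 119:963--995, 2005.

\bibitem{LZ} T.~J. Lyons and W.~A. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\em Ast\'erisque}, 157--158:249--271, 1988.

\bibitem{Mos} U.~Mosco. Composite media and asymptotic Dirichlet forms. {\em J. Funct. Anal.}, 123:368--421, 1994.

\bibitem{Onuki} A.~Onuki. {\em Phase transition dynamics}. Cambridge University Press, 2002.

\bibitem{RYZ} M.~R\"ockner, H.~Yang, and R.~Zhu. Conservative stochastic two-dimensional Cahn--Hilliard equation. {\em Ann. Appl. Probab.}, 31:1336--1375, 2021.

\bibitem{Sca} L.~Scarpa. Analysis and optimal velocity control of a stochastic convective Cahn--Hilliard equation. {\em J. Nonlinear Sci.}, 31, 2021. arXiv:2007.14735.

\bibitem{SHH} E.~D. Siggia, B.~I. Halperin, and P.~C. Hohenberg. Renormalization-group treatment of the critical dynamics of the binary-fluid and gas-liquid transitions. {\em Phys. Rev. B}, 13:2110--2123, 1976.

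\bibitem{TM} T.~Tachim Medjo. On the existence and uniqueness of solution to a stochastic 2D Cahn--Hilliard--Navier--Stokes model. {\em J. Differential Equations}, 263:1028--1054, 2017.

\bibitem{TTV} P.~Tarr\`es, B.~T\'oth, and B.~Valk\'o. Diffusivity bounds for 1D Brownian polymers. {\em Ann. Probab.}, 40:695--713, 2012.

\bibitem{Wid} K.-O. Widman. H\"older continuity of solutions of elliptic systems. {\em Manuscripta Math.}, 5:299--308, 1971.

\bibitem{Yam} K.~Yamazaki. Remarks on the two-dimensional Cahn--Hilliard equation forced by divergence of space-time white noise. arXiv:2608.29534, 2026.

\end{thebibliography}

\end{document}
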